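\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\S{{\mathbb S}}
\def\cqfd{\hfill$\Box$\medskip}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{A minimal surface which is quasi-periodic\\ in every direction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\em Abstract : we construct properly embedded minimal surfaces in $\R^3$ which are sections of a smooth closed hypersurface of a 4-torus and have only finitely many symmetries. They are quasi-periodic in all directions of space and periodic in none.}

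\section{Introduction}

A quasi-crystal has no period, and yet each finite part of it reappears all over space, in every direction and with bounded gaps. This paper is about minimal surfaces which behave in this way.

\medskip

Following a suggestion of H. Rosenberg, Mazet and Traizet \cite{MT} call a minimal surface quasi-periodic when it is the smooth limit, on compact sets, of a diverging sequence of its own translates. They found a non-periodic example in $\R^2\times\S^1$ and asked for one in $\R^3$. Morabito and Traizet \cite{MoT} gave such examples: stacks of planes joined by finitely many necks at each level. Later, Chen and Traizet \cite{CT} obtained doubly periodic surfaces whose layers can be piled up in any order.

In all these constructions the aperiodic order is one-dimensional. In the remaining directions the surface either is periodic or has flat ends. Minimal surfaces with true quasi-crystalline order were considered in physics by Sheng and Elser \cite{SE}, but we know of no existence proof.

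\medskip

We use the notion of quasi-periodicity that is standard in crystallography (see for instance \cite{El}).

\begin{definition}
A surface of $\R^3$ is a section of rank $r$ if it is of the form $\iota^{-1}(\cM)$, where $\iota$ is an affine map with dense image from $\R^3$ to an $r$-dimensional torus, and $\cM$ is a smooth closed embedded hypersurface of this torus, transverse to all translates of $\iota$.
\end{definition}

This is much stronger than the definition of \cite{MT}. For every $\eta>0$, every large enough ball of $\R^3$ contains a translation vector which moves a section by less than $\eta$, uniformly on the whole surface. If $r\leq3$, the map $\iota$ is not injective and the section is periodic. So the rank in the next theorem is the least possible.

\begin{theorem}\label{th1}
There exists a connected, properly embedded minimal surface in $\R^3$ which is a section of rank $4$ and whose isometry group is finite. It can be chosen to be a normal graph, of arbitrarily small $C^2$ norm, over either of the Schwarz surfaces P and D. In particular it has bounded curvature, infinite genus and one end.
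\end{theorem}

The same construction works in the ambient space of \cite{MT}. It gives a surface which is quasi-periodic in all horizontal directions instead of one.

\begin{theorem}\label{th2}
There exists a properly embedded minimal surface of bounded curvature in a flat product $\R^2\times\S^1$ whose isometry group is finite and whose lift to $\R^3$ is a section of rank $4$.
\end{theorem}

Here is an outline of the construction. We start from a triply periodic minimal surface $M$ and look for a Jacobi field $e^{ik\cdot x}\phi(x)$, with $\phi$ periodic. The real vectors $k$ for which such a field exists form the {\em Fermi surface} of $M$. Near $k=0$ it is governed by the second variation of area under deformations of the lattice. For P and D we compute this variation with elliptic integrals, and we find that the Fermi surface has a curved sheet. Related computations can be found in \cite{Br,ES,FH}.

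\medskip

We then continue the Jacobi field to a minimal graph $u(x)=U(x,k\cdot x)$, where $U$ is periodic in both variables. The surface has no period when $k$ is totally irrational. But in that case the multiples $nk$ are dense modulo the dual lattice, so they come arbitrarily close to the Fermi surface and produce small divisors.

We treat these by the method of Craig, Wayne and Bourgain \cite{CW,Bo}: a Newton scheme, combined with a multiscale analysis based on Cartan's estimate and on real algebraic geometry \cite{BGS}. Gevrey weights are used in this context in \cite{Sh}, and the interplay of a low and a high norm in \cite{BB}. Our equation is quasilinear, it is degenerate because of translations, and it has no external parameter, so we prove all the estimates we need. Translations are handled with Lagrange multipliers, by the argument of Kapouleas used in \cite{KPS}.

\medskip

Some natural questions are left open. Our examples stay close to a crystal, so they cannot have icosahedral or any other non-crystallographic symmetry. We do not obtain ranks above $4$. We also do not know whether the gyroid satisfies the hypothesis of our general result, Theorem \ref{th3}.

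\section{Preliminaries}

\subsection{The Jacobi operator}\label{sec-jacobi}

Let $M$ be a connected, embedded, non-flat triply periodic minimal surface, with position vector $x$ and unit normal $\nu$. Let $\Lambda$ be the lattice of translations preserving $M$ and $\nu$. Put $\Sigma=M/\Lambda$ and $\Lambda^*=\{\eta:\eta\cdot\Lambda\subset2\pi\Z\}$.

The mean curvature of the normal graph $x+u\nu$ is
$$\cH(u)=Ju+\cN(ju),\qquad J=\Delta+|d\nu|^2,\qquad ju=(u,\nabla u,\nabla^2u),$$
where $\cN$ is a convergent power series with smooth coefficients on $\Sigma$, starting at order two. We assume that $M$ has {\em nullity three}: the kernel of $J$ on $\Sigma$ consists of the functions $\nu_v=v\cdot\nu$. This holds for P and D by the work of Ross \cite{Ro}; see the introduction of \cite{ES}.

\medskip

For $\xi\in\C^3$, conjugating by $e^{i\xi\cdot x}$ turns $\nabla$, $j$, $J$ into operators on $\Sigma$,
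$$\nabla_\xi=\nabla+i\xi^T,\qquad j_\xi=(1,\nabla_\xi,\nabla_\xi^2),\qquad J(\xi)=J+2i\,\xi^T\!\cdot\nabla-\xi^T\!\cdot\xi^T,$$
where $\xi^T$ is the tangential part of $\xi$.

For real $\xi$, let $X_\xi$ and $Y_\xi$ be the Sobolev spaces $H^4(\Sigma)$ and $H^2(\Sigma)$, with the Hilbert norms defined by $\nabla_\xi$. These norms differ from the usual ones by factors at most $C(1+|\xi|)^4$ and $C(1+|\xi|)^2$. For $\eta\in\Lambda^*$, multiplication by $e^{i\eta\cdot x}$ identifies all the objects at $\xi+\eta$ isometrically with those at $\xi$. Since $\R^3/\Lambda^*$ is compact, the following facts hold with constants independent of $\xi$ and $\xi'$.
\begin{itemize}
\item For $\zeta$ in a bounded subset of $\C^3$, the operators $j_{\xi+\zeta}$ and $J(\xi+\zeta)$ are bounded from $X_\xi$ to $Y_\xi$. If $\zeta$ is real, the norms at $\xi$ and at $\xi+\zeta$ are equivalent.
\item The product $Y_\xi\times Y_{\xi'}\to Y_{\xi+\xi'}$ is bounded.
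\item There is an operator $R_\xi:X_\xi\to Y_\xi$ of rank at most $m$ such that $\|R_\xi\|\leq C$ and $\|(J(\xi)+R_\xi)^{-1}\|\leq C$.
\end{itemize}

The Fermi surface is the set
$$\cZ=\{\xi\in\R^3:\ J(\xi)\mbox{ is not invertible}\}.$$
It is closed, symmetric about $0$ and $\Lambda^*$-periodic. Locally it is the zero set of an analytic determinant. So a connected analytic submanifold of $\R^3$ either lies in $\cZ$ or meets it in a nowhere dense set, which is discrete in the case of a curve.

\subsection{Matrices with off-diagonal decay}

We fix once and for all
$$\alpha=0.995,\qquad b=0.99,\qquad c=0.005.$$
A {\em matrix} on a finite interval $I\subset\Z$ is a family of operators $A_{nn'}:X_{n'}\to Y_n$ between Hilbert spaces, with $n,n'\in I$. We write $A_{I',I''}$ for its submatrices and $A_{I'}=A_{I',I'}$. The norm
$$|A|_\sigma=\max_n\sum_{n'}e^{\sigma|n-n'|^\alpha}\|A_{nn'}\|$$
is submultiplicative. Any bound on an inverse includes the assertion that the inverse exists.

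\begin{lemma}\label{lem-patch}
Let $\sigma\geq1$, $B\geq2$, $|A|_\sigma\leq B$ and $S\subset I$. Assume the following.
\begin{enumerate}
\item Each $n\in I\setminus S$ lies in an interval $I_n\subset I$ such that $|A_{I_n}^{-1}|_\sigma\leq B$ and, with $d_n=\dist(n,I\setminus I_n)$,
$$|A_{I_n}^{-1}|_\sigma\,|A_{I_n,I\setminus I_n}|_\sigma\leq\tfrac12\exp((1-\alpha)d_n^\alpha).$$
\item For each $n\in S$ there is $E_n:Y_n\to X_n$, of norm at most $B$, such that the row $(E_nA_{nn'})_{n'}$ is the sum of the $n$-th row of the identity, a diagonal entry of rank at most $m$, and a row of $|\cdot|_\sigma$ norm at most $1/2$.
\end{enumerate}
Then there is a matrix $E$ with $|E|_\sigma\leq5B^3$ such that $EA-1$ has rank at most $m\,\#S$. In particular, if $S$ is empty and $A$ is Fredholm of index $0$, then $|A^{-1}|_\sigma\leq5B^3$.
\end{lemma}

Proof : define $E'$ row by row. For $n\notin S$, take the $n$-th row of $A_{I_n}^{-1}$, extended by zero. For $n\in S$, put $E_n$ on the diagonal. Then $E'A=1+K+R$, where $R$ has rank at most $m\,\#S$ and $|K|_\sigma\leq B^2$. For $n\notin S$, the $n$-th row of $K$ vanishes at distance less than $d_n$ from the diagonal. Hence $|K|_{\alpha\sigma}\leq1/2$.

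If $0\leq y\leq y'$, then $(y'+y)^\alpha\leq y'^\alpha+\alpha y^\alpha$. So if $y_i$ is the largest of $y_1,\dots,y_p\geq0$,
$$(y_1+\dots+y_p)^\alpha\leq y_i^\alpha+\alpha\sum_{l\neq i}y_l^\alpha.$$
This gives $|K^p|_\sigma\leq p\,|K|_\sigma|K|_{\alpha\sigma}^{p-1}$. Therefore $|(1+K)^{-1}|_\sigma\leq1+4B^2$, and we take $E=(1+K)^{-1}E'$. \cqfd

\subsection{Three estimates on small values}

We use the following classical results.
\begin{itemize}
\item {\em Cartan's estimate} \cite[Lecture 11]{Le}. Let $f$ be holomorphic on $|s-s_0|<12\rho$, with $|f|\leq e^a$, and suppose $|f(s_1)|\geq e^{-a}$ for some $|s_1-s_0|\leq\rho$. For $K\geq1$, we have $|f|\geq e^{-CKa}$ on $|s-s_0|\leq\rho$, outside disks whose radii add up to at most $C\rho e^{-K}$.
\item {\em Wongkew's estimate} \cite{Wo}. Let $P\not\equiv0$ be a real polynomial of degree at most $D$ on $\R^d$, and let $Dh\leq1$. The $h$-neighborhood of the zeros of $P$ in a fixed ball has volume at most $CDh$.
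\item {\em The sublevel estimate.} If a real function satisfies $|g^{(p)}|\geq1$ on an interval, then the set where $|g|\leq\eta$ has measure at most $C_p\eta^{1/p}$.
\end{itemize}
The next lemma is a version of Bourgain's matrix-valued Cartan estimate \cite{Bo}.

\begin{lemma}\label{lem-cartan}
Let $s_0\in\R$, $r\geq1$ and $B'\geq B\geq2$. Let $A(s)$, $|s-s_0|<12\rho$, be a holomorphic family of operators between Hilbert spaces. Assume that
\begin{itemize}
\item $A(s_0)$ is Fredholm of index $0$, and $\|A(s_0)v\|\geq\|v\|/B$ on a closed subspace of codimension at most $r$;
\item $\|A(s)-A(s_0)\|\leq1/(2B)$ for all $s$;
\item $\|A(s_1)^{-1}\|\leq B'$ for some $|s_1-s_0|\leq\rho$.
\end{itemize}
Then for $K\geq1$ we have $\|A(s)^{-1}\|\leq\exp(CKr\log B')$ on $[s_0-\rho,s_0+\rho]$, outside a set of measure $C\rho e^{-K}$.
\end{lemma}

Proof : write $A(s_0)=OT$ with $O$ unitary and $T\geq0$. The operator $R=O(\max(T,1/B)-T)$ has rank at most $r$ and norm at most $1/B$. Moreover $\widetilde A(s)=A(s)+R$ satisfies $\|\widetilde A(s)^{-1}\|\leq2B$.

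Put $Z=\widetilde A^{-1}R$ and $f=\det(1-Z)$. Then $A=\widetilde A(1-Z)$, $\|Z\|\leq2$ and $|f|\leq3^r$. Since $(1-Z)^{-1}=1+A^{-1}R$, we have $|f(s_1)|\geq(1+B')^{-r}$. Cramer's rule on the sum of the ranges of $Z$ and $Z^*$ gives $\|(1-Z)^{-1}\|\leq3^{2r}/|f|$. Apply Cartan's estimate to $f$. \cqfd

\section{The Fermi surface}

Let $\Pi\subset\R^3$ be a subspace of dimension $d\in\{2,3\}$ spanned by vectors of $\Lambda^*$. The orthogonal projection $\Gamma$ of $\Lambda$ on $\Pi$ is the lattice dual to $\Lambda^*\cap\Pi$. The case $d=3$ will give Theorem \ref{th1} and the case $d=2$ will give Theorem \ref{th2}.

\begin{definition}
An analytic arc $t\mapsto k^0(t)\in\cZ\cap\Pi$, with $k^0(0)=k_*$, is admissible if
\begin{itemize}
\item[(A1)] $\ker J(k_*)=\C\phi$, and $\langle\partial_{e_*}J(k_*)\phi,\phi\rangle_{L^2}\neq0$ for some $e_*\in\Pi$;
\item[(A2)] $nk_*\notin\cZ$ for all integers $|n|\geq2$;
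\item[(A3)] the first $d$ derivatives of $k^0$ at $0$ span $\Pi$, and $\partial_tk^0(0)\cdot\gamma\neq0$ for all $\gamma\in\Gamma\setminus\{0\}$.
\end{itemize}
\end{definition}

The goal of this section is to find admissible arcs for P and D.

\subsection{Long waves}

Let $V,W$ be vector fields along $M$ with periodic differentials. In an orthonormal tangent frame $(\tau_i)$, the second variation of the area of one period is
$$\cI(V,W)=\int_\Sigma\Big[\sum_i(\partial_iV\cdot\nu)(\partial_iW\cdot\nu)+\mbox{div}\,V\,\mbox{div}\,W-\sum_{i,l}(\partial_iV\cdot\tau_l)(\partial_lW\cdot\tau_i)\Big].$$
It vanishes when $W$ is constant. Since $M$ is minimal, it also vanishes when $W$ is periodic and tangent.

We say that $V$ is an {\em equilibrium} for a $3\times3$ matrix $H$ if $V-Hx$ is periodic and $\cI(V,W)=0$ for all periodic $W$. The number $\cQ(H)=\cI(V,V)$ then depends only on $H$.

\medskip

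Take $H=v\otimes\xi$, so that $Hx=(\xi\cdot x)v$. For periodic functions $f,f'$, the formula gives
$$\cI(Hx,Hx)=\int|\xi^T|^2\nu_v^2,\qquad\cI(Hx,f\nu)=-2\int f\,\xi^T\!\cdot\nabla\nu_v,$$
and $\cI(f\nu,f'\nu)=-\int fJf'$. The field $\nu_{v'}\nu$ is a constant minus a tangent field, so $\xi^T\!\cdot\nabla\nu_v$ is orthogonal to $\ker J$. We can therefore solve $Jf_v=-2\,\xi^T\!\cdot\nabla\nu_v$, and $Hx+f_v\nu$ is an equilibrium. By linearity every $H$ has an equilibrium, and $\cQ$ is a quadratic form. Define a real symmetric matrix $Q(\xi)$ by
\begin{equation}\label{eq-Q}
Q(\xi)v\cdot v=\cQ(v\otimes\xi)=\int|\xi^T|^2\nu_v^2+\int f_vJf_v.
\end{equation}

For small $\xi$, let $S(\xi)$ be the Schur complement of $J(\xi)$ on $\ker J$, viewed as a Hermitian form in $v\in\C^3$. It is analytic in $\xi$, and $\xi\in\cZ$ if and only if $\det S(\xi)=0$. Its linear term $2i\int\nu_{v'}\,\xi^T\!\cdot\nabla\nu_v$ is zero. Its quadratic term, for real $v,v'$, is
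$$-\int|\xi^T|^2\nu_v\nu_{v'}-2\int\nu_{v'}\,\xi^T\!\cdot\nabla f_v.$$
Integrating by parts and using $\mbox{div}\,\xi^T=0$, we obtain
\begin{equation}\label{eq-S}
S(\xi)=-Q(\xi)+O(|\xi|^3).
\end{equation}

\subsection{The surfaces P and D}

\begin{proposition}\label{prop-cone}
If $M$ is P or D, the cone $\det Q=0$ has a point $\xi_0$ where $\nabla\det Q\neq0$ and near which the cone is not contained in a plane.
\end{proposition}

Proof : both surfaces have the symmetry of a cube, whose axes we take as coordinate axes. Split a matrix $H$ into its scalar part $H_0$, its antisymmetric part $H_a$, its traceless diagonal part $H_E$ and its symmetric off-diagonal part $H_T$. These are inequivalent irreducible representations of the rotation group of the cube. So $\cQ$ is a linear combination of their squared norms.

To find the coefficients, consider minimal immersions $x_s$ of the universal cover of $\Sigma$, with $x_0=x$, such that $dx_s$ and the conjugate form $dx_s^*$ are defined on $\Sigma$. Suppose that at $s=0$ their cohomology classes satisfy
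$$\partial_s[dx_s]=H[dx],\qquad\partial_s[dx_s^*]=H^*[dx^*].$$
The first variation of area at $x_s$ in the direction $W$ is $\sum_i\int dW_i\wedge dx^*_{s,i}$. Differentiating in $s$, we see that $\partial_sx_s$ is an equilibrium for $H$. By symmetry $\int dx_i\wedge dx_l^*=\frac23|\Sigma|\delta_{il}$, so
$$\cQ(H)=\tfrac23|\Sigma|\,\langle H,H^*\rangle.$$
For homotheties and rotations, $H^*=H$. Therefore
\begin{equation}\label{eq-elastic}
\cQ(H)=\tfrac23|\Sigma|\left(|H_0|^2+|H_a|^2+m_E|H_E|^2+m_T|H_T|^2\right)
\end{equation}
for some constants $m_E$ and $m_T$.

\medskip

We compute these constants from the Weierstrass data
$$\Phi=(1-z^2,\,i(1+z^2),\,2z)\frac{dz}{w},\qquad w^2=z^8+\lambda z^4+1+s(z^6+z^2).$$
For $\lambda=14$ and $s=0$, the real part of $\int\Phi$ is P and the imaginary part is D (see \cite{ES}). The substitution $z\mapsto e^{i\pi/4}z$ shows that for $\lambda=-14$ and $s=0$, the real part is D and the imaginary part is P, both rotated by $\pi/4$ about the vertical axis. So the matrix $H_1=\mbox{diag}(1,-1,0)$ is of type $E$ when $\lambda=14$ and of type $T$ when $\lambda=-14$.

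With $u=z+1/z$, the first component of $\Phi$ is the pull-back of an elliptic differential:
$$\Phi_1=\frac{-du}{\sqrt{u^4+(s-4)u^2+2+\lambda-2s}}.$$
This differential has a real period $\Omega(s)$ and an imaginary period $i\Omega'(s)$. Hence $[\mbox{Re}\,\Phi_1]$ is proportional to $\Omega(s)$ and $[\mbox{Im}\,\Phi_1]$ is proportional to $\Omega'(s)$.

The substitution $z\mapsto iz$ shows that $\Phi_2$ behaves in the same way, with $-s$ in place of $s$. The form $\Phi_3$ is the pull-back of an elliptic differential by $z\mapsto z^2$, and the same substitution shows that its periods are even in $s$. So for the real part of $\int\Phi$,
$$H=(\partial_s\log\Omega)\,H_1,\qquad H^*=(\partial_s\log\Omega')\,H_1.$$
For the imaginary part, $H$ and $H^*$ are exchanged.

\medskip

Let $K(\mu)$ and $E(\mu)$ be the complete elliptic integrals of parameter $\mu$. Put
$$\chi(\mu)=\frac{d\log K}{d\mu}=\frac{E/K-1+\mu}{2\mu(1-\mu)},\qquad\chi_1=\chi(\tfrac14),\qquad\chi_3=\chi(\tfrac34).$$

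If $\lambda=14$, then up to constant factors $\Omega=p^{-1/4}K(\mu)$ and $\Omega'=p^{-1/4}K(1-\mu)$, where $p=16-2s$ and $\mu=\frac12+\frac{4-s}{4\sqrt p}$. At $s=0$ we have $\mu=\frac34$ and $\partial_s\mu=-\frac3{64}$, so
$$\partial_s\log\Omega=(2-3\chi_3)/64,\qquad\partial_s\log\Omega'=(2+3\chi_1)/64.$$

If $\lambda=-14$, the quartic factors as $(u^2-p)(u^2+p')$, with $p=6-s/2+O(s^2)$ and $p'=2+s/2+O(s^2)$. Up to constant factors $\Omega=K(\mu)/\sqrt{p+p'}$ and $\Omega'=K(1-\mu)/\sqrt{p+p'}$, where $\mu=p'/(p+p')$. So at $s=0$
$$\partial_s\log\Omega=\chi_1/16,\qquad\partial_s\log\Omega'=-\chi_3/16.$$

The classical values
$$K(\tfrac14)=1.685750,\quad E(\tfrac14)=1.467462,\quad K(\tfrac34)=2.156516,\quad E(\tfrac34)=1.211056$$
give $\chi_1=0.32136$ and $\chi_3=0.83088$, to five decimals. For P we get
$$m_E=\frac{2+3\chi_1}{2-3\chi_3}\approx-6.017,\qquad m_T=-\frac{\chi_1}{\chi_3}\approx-0.387.$$
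For D we get the reciprocals, $m_E\approx-0.166$ and $m_T\approx-2.586$.

\medskip

By (\ref{eq-Q}) and (\ref{eq-elastic}), the eigenvalues of $Q(\xi)$ are, up to a common positive factor,
$$\begin{array}{l|lll}
\xi=(1,0,0)&(1+2m_E)/3&(1+m_T)/2&(1+m_T)/2\\
\xi=(1,1,0)&(2+m_E+3m_T)/6&(1+m_E)/2&(1+m_T)/2\\
\xi=(1,1,1)&(1+2m_T)/3&(3+2m_E+m_T)/6&(3+2m_E+m_T)/6
\end{array}$$
The first eigenvector in each row is $\xi$. It follows that $\det Q>0$ at $(1,1,0)$ for both surfaces. For P, $\det Q<0$ at $(1,0,0)$. For D, $\det Q<0$ at $(1,1,1)$, since $3+2m_E+m_T\approx0.082\neq0$.

So the sextic $\det Q$ has an irreducible real factor $f$, of odd multiplicity, which changes sign.

Suppose $f$ is linear. The plane $f=0$ has at most six images under the rotations of the cube, so it is orthogonal to a rotation axis. It then contains a direction of type $(1,1,0)$, which is impossible.

Suppose $f$ is nonlinear and multiple. Then $\det Q$ is a constant times $f^3$, and $f$ is an invariant quadratic form. Such a form is definite, which is again impossible.

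Hence $f$ is a simple irreducible factor of degree at least $2$, and a generic point of its two-dimensional real zero set is as required. \cqfd

\subsection{Admissible arcs}

\begin{proposition}\label{prop-arc}
If $M$ is P or D, there is an admissible arc for $\Pi=\R^3$, and there is one for some plane $\Pi$.
\end{proposition}

Proof : choose linear coordinates in which $\xi_0=(1,0,0)$ and the derivative of $\det Q$ at $\xi_0$ in the third direction is not zero. Write $\xi=r(1,y,z)$. By (\ref{eq-S}), the function $r^{-6}\det S(\xi)$ is analytic in $(r,y,z)$ and equals $-\det Q(1,y,z)$ at $r=0$. Near the origin, its zero set is a graph $z=g(r,y)$ on which its $z$-derivative does not vanish. For $r>0$, this graph is the part of $\cZ$ in the region considered.

We claim that $g$ depends on $r$. If not, $\cZ$ contains a segment of each line $\R(1,y,g(0,y))$, hence the whole line. The cone is not planar, so for all but countably many $y$ this line is orthogonal to no non-zero vector of $\Lambda$. Such a line is dense modulo $\Lambda^*$, so $\cZ=\R^3$. This contradicts (\ref{eq-S}), since $\det Q\not\equiv0$.

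Thus $g=g_0(y)+g_p(y)r^p+O(r^{p+1})$ with $p\geq1$ and $g_p\not\equiv0$. Take $\Pi=\R^3$, or take for $\Pi$ a plane spanned by vectors of $\Lambda^*$ which crosses the cone transversally at a point where $g_p\neq0$. Such planes exist by density. In the second case, the graph meets $\Pi$ in a curve on which the direction of $\xi$ varies with $r$ at order exactly $r^p$.

In both cases, the part $r>0$ of the graph gives a connected analytic hypersurface $Z$ of $\Pi$, with $0$ in its closure, which is not a piece of a cone. So $Z$ lies in no affine hyperplane of $\Pi$. Comparing the terms of order $r^p$ also shows that $nZ\not\subset\cZ$ for each $n\geq2$.

At the points of $Z$, the restriction of $\det S$ to $\Pi$ has a simple zero. So $S$ has a simple zero eigenvalue with non-zero derivative along $\Pi$, which is (A1). By Baire's theorem we can choose $k_*\in Z$ such that (A2) holds, the second fundamental form of $Z$ at $k_*$ is not zero, and no non-zero $\gamma\in\Gamma$ is normal to $Z$ at $k_*$.

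If $d=2$, the arc is $Z$ itself. If $d=3$, choose a tangent vector $e_0$ which is not an asymptotic direction and is orthogonal to no non-zero $\gamma\in\Gamma$. Complete it to a basis $(e_0,e_1)$ of the tangent plane, and take the arc of $Z$ lying over $te_0+t^3e_1$. \cqfd

\section{The linear problem}

From now on, $M$ is any surface as in section \ref{sec-jacobi} which has an admissible arc.

Lines of $\Pi$ with direction $\partial_tk^0(0)$ are dense modulo $\Lambda^*\cap\Pi$, by (A3). By (A2), none of them lies in $\cZ$. By compactness, there is a closed ball $\cE\subset\Pi$ centered at $\partial_tk^0(0)$ such that no line of $\Pi$ with direction in $\cE$ lies in $\cZ$.

Fix $\kappa>0$. We say that $k\in\Pi$ satisfies $(D_N)$ if
$$\dist(k\cdot\gamma,2\pi\Z)\geq\kappa|\gamma|^{-18}\qquad\mbox{for all }\gamma\in\Gamma\mbox{ with }0<|\gamma|\leq N.$$

\subsection{The large deviation estimate}

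Let $k\in\Pi$ and $\sigma\in[1,2]$. Let $q=(q_p)_{p\in\Z}$ be coefficient fields on $\Sigma$, to be paired with 2-jets, such that
\begin{equation}\label{eq-q}
\sum_pe^{\sigma|p|^\alpha}\|q_p\|_{Y_{pk}}\leq\delta.
\end{equation}
We consider the matrix
\begin{equation}\label{eq-L}
L(\xi)_{nn'}=\delta_{nn'}J(\xi+nk)+q_{n-n'}\cdot j_{\xi+n'k}.
\end{equation}
It satisfies $L_{I+n}(\xi)=L_I(\xi+nk)$. For real $\xi$, we measure its entries from $X_{\xi+n'k}$ to $Y_{\xi+nk}$, and we call these the norms at $\xi$. The term involving $q$ then has norm at most $C\delta$.

\begin{proposition}\label{prop-ldt}
There are $\ell_0$ and $\delta>0$, depending only on $M$, $\Pi$, $\cE$ and $\kappa$, with the following property. Let $I$ be an interval of $\ell\geq\ell_0$ integers, and assume (\ref{eq-q}) and $(D_\ell)$. Let $\xi\in\Pi$ and $e\in\cE$. Let $A(s)$, $|s|<2$, be a holomorphic family of matrices on $I$ such that, in the norms at $\xi$,
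$$|A(s)-L_I(\xi+se)|_\sigma\leq\delta\exp(-\ell^{\,0.0001}).$$
Then $|A(s)^{-1}|_\sigma\leq e^{\ell^b}$ for all $s\in[-1,1]$ outside a set of measure $e^{-\ell^c}$.
\end{proposition}

The proof is by induction on $\ell$. All constants in it are uniform for $\delta$ small. We choose $\ell_0$ large first and $\delta$ afterwards. Note that for real $s$, the matrix $A(s)$ is Fredholm of index $0$: adding the operators $R_{\xi+se+nk}$ on the diagonal makes it invertible.

\subsection{Counting the resonant sites}

Let $\ell\geq\ell_0^{100000}$ and $l=\lfloor\ell^{\,0.00001}\rfloor$. Let $\cB$ be the set of $\xi\in\Pi$ at which the bound $|L_{[1,l]}(\xi)^{-1}|_\sigma\leq e^{2l^b}$ fails.

\begin{lemma}\label{lem-count}
Assume $(D_\ell)$, and assume that Proposition \ref{prop-ldt} holds at scale $l$. For any $\xi\in\Pi$, an interval of $\ell$ integers contains at most $\ell^{\,0.955}$ integers $n$ such that $\xi+nk\in\cB$.
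\end{lemma}

Proof : write $L=L_{[1,l]}$. Apply the proposition with $A(s)=L(\xi+se)$ and integrate over $\xi$. This shows that
\begin{equation}\label{eq-fubini}
|L(\xi)^{-1}|_\sigma\leq Ce^{l^b}
\end{equation}
outside a subset of measure $Ce^{-l^c}$ of the torus $\Pi/(\Lambda^*\cap\Pi)$.

Fix $\xi_1\in\Pi$ and use the norms at $\xi_1$. Factor the diagonal matrix with entries $R_{\xi_1+nk}$ as $GG'$, where $G$ and $G'$ are bounded diagonal matrices and the intermediate spaces are $\C^m$. By a Neumann series, $\widetilde L=L+GG'$ satisfies $|\widetilde L(\xi)^{-1}|_\sigma\leq C$ on a complex ball $|\xi-\xi_1|<\rho_*$ of fixed radius. The finite matrix $T=1-G'\widetilde L^{-1}G$ is holomorphic and bounded on this ball, and
$$T^{-1}=1+G'L^{-1}G,\qquad L^{-1}=\widetilde L^{-1}+\widetilde L^{-1}GT^{-1}G'\widetilde L^{-1}.$$
So $1+|L^{-1}|_\sigma$ and $1+|T^{-1}|_\sigma$ are comparable.

The Taylor polynomial $\widehat T$ of $T$, of degree $l$, satisfies $|T-\widehat T|_\sigma\leq Ce^{-l}$ for $|\xi-\xi_1|\leq\rho_*/3$. For real $\xi$ in this smaller ball, put
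$$P(\xi)=|\det\widehat T|^2\Big(\sum_{n,n'}e^{2\sigma|n-n'|^\alpha}\|(\widehat T^{-1})_{nn'}\|_{HS}^2-e^{3l^b}\Big).$$
This is a real polynomial of degree at most $2ml^2$. The sum in it is comparable to $|\widehat T^{-1}|_\sigma^2$, up to factors $Cl$. Since $l$ is large, it follows that $P\geq0$ on $\cB$, and that $P<0$ wherever (\ref{eq-fubini}) holds.

Put $h=\ell^{-1/21}$ and consider a grid of cubes of side $h$. A cube which meets $\cB$ near $\xi_1$ either lies in $\{P>0\}$ or meets $\{P=0\}$. We apply Wongkew's estimate, with finitely many centers $\xi_1$. We find that the image of $\cB$ in the torus is covered by at most $Ch^{-d}(e^{-l^c}+l^2h)$ cubes.

Each cube has a Fej\'er majorant: a non-negative trigonometric polynomial, at least $1$ on the cube, with frequencies $\gamma\in\Gamma$, $|\gamma|\leq C/h$, and with coefficients at most $Ch^d$. Sum it over $\ell$ consecutive points $\xi+nk$. By $(D_\ell)$, the cube contains at most
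$$Ch^d(\ell+h^{-d}h^{-18})\leq Ch^d\ell$$
of these points. The total number is at most $C\ell(e^{-l^c}+l^2h)\leq\ell^{\,0.955}$. \cqfd

\subsection{Proof of Proposition \ref{prop-ldt}}

{\em The first scales.} Let $\rho>0$ be a small constant. By the choice of $\cE$ and by compactness, every segment $\{\xi+se:|s|\leq\rho\}$ contains a point where $\|J^{-1}\|\leq C$. Apply Lemma \ref{lem-cartan} to $s\mapsto J(\xi+nk+se)$, with $r=m$ and $K=\ell^{\,0.01}$. Outside a subset of $[-1,1]$ of measure $C\ell e^{-K}\leq e^{-\ell^c}$, we get
$$\|J(\xi+nk+se)^{-1}\|\leq e^{CK}\leq\tfrac12e^{\ell^b}\qquad\mbox{for all }n\in I.$$
A Neumann series now proves the proposition for $\ell_0\leq\ell<\ell_0^{100000}$, provided $\delta$ is small enough.

\medskip

{\em The induction step.} Let $\ell\geq\ell_0^{100000}$, let $l$ be as above, and let $l_1=\lfloor\ell^{\,0.01}\rfloor$. Fix $s_0\in[-1,1]$. For each $n\in I$, choose an interval $I_n\subset I$ of $l$ integers which contains $n$ and satisfies $d_n\geq l/3$. Write $I_n=[1,l]+p_n$, and let
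$$S=\{n\in I:\ \xi+s_0e+p_nk\in\cB\}.$$
Each interval is chosen at most $l$ times, so $\#S\leq\ell^{\,0.96}$ by Lemma \ref{lem-count}.

For $n\notin S$ we have $|A_{I_n}(s_0)^{-1}|_\sigma\leq e^{3l^b}$, because $|A-L_I|_\sigma\leq\exp(-l^{10})$. Since $b<\alpha$, the first hypothesis of Lemma \ref{lem-patch} holds with $B=e^{3l^b}$. The second holds with $E_n=(J(\xi')+R_{\xi'})^{-1}$, where $\xi'=\xi+s_0e+nk$. So there is a matrix $E$ with $|E|_\sigma\leq5e^{9l^b}$ such that $EA(s_0)-1$ has rank at most $r=m\ell^{\,0.96}$.

For $n_0\in I$, consider the Hilbert norm
$$\|v\|_{n_0}^2=\sum_{n\in I}e^{-2\sigma|n-n_0|^\alpha}\|v_n\|^2.$$
The corresponding operator norms of any matrix $G$ satisfy
\begin{equation}\label{eq-norms}
\|G\|_{n_0}\leq\sqrt\ell\,|G|_\sigma,\qquad|G|_\sigma\leq\ell\max_{n_0}\|G\|_{n_0}.
\end{equation}
So the first hypothesis of Lemma \ref{lem-cartan} holds in this norm, with $B=e^l$. By Cauchy's estimate, the second holds with $\rho=e^{-2l}$.

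For the third hypothesis, apply the proposition at scale $l_1$ to all subintervals of $I$ of that length. The union of the exceptional sets has measure at most $\ell e^{-l_1^c}$. This is less than $\rho$, because $l_1^c\geq l^5/2$. So there is $s_1\in[-1,1]$, with $|s_1-s_0|\leq\rho$, which is exceptional for none of these subintervals. Lemma \ref{lem-patch} with $S=\emptyset$ gives
$$\|A(s_1)^{-1}\|_{n_0}\leq5\sqrt\ell\,e^{3l_1^b}\leq e^{l_1}.$$

We now apply Lemma \ref{lem-cartan} with $B'=e^{l_1}$ and $K=\ell^{\,0.01}$. We obtain $\|A(s)^{-1}\|_{n_0}\leq\exp(C\ell^{\,0.98})$ on $[s_0-\rho,s_0+\rho]$, outside a set of measure $C\rho e^{-K}$. Cover $[-1,1]$ by $C/\rho$ such intervals and let $n_0$ vary. The total exceptional measure is at most $C\ell e^{-K}\leq e^{-\ell^c}$. For all other $s$, (\ref{eq-norms}) gives $|A(s)^{-1}|_\sigma\leq e^{\ell^b}$. \cqfd

\section{The nonlinear problem}

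Write $\S^1=\R/2\pi\Z$. In this section we prove the following result.

\begin{theorem}\label{th3}
Assume that $M$ has nullity three and has an admissible arc $k^0$ in $\Pi$. For every small $\eps>0$ there is a set of parameters $t$, of positive measure, for each of which there are $k\in\Pi$ and a smooth real function $U$ on $\Sigma\times\S^1$ such that
\begin{enumerate}
\item $|k-k^0(t)|\leq C\sqrt\eps$, and $k\cdot\gamma\notin2\pi\Z$ for all $\gamma\in\Gamma\setminus\{0\}$;
\item $\|U\|_{C^2}\leq C\eps$, and the first Fourier coefficient of $U$ along $\S^1$ is not zero;
\item for every $\theta$, the normal graph of $u_\theta(x)=U(x,\theta+k\cdot x)$ over $M$ is minimal.
\end{enumerate}
\end{theorem}

\subsection{The equation}

For a function $V=\sum V_n(x)e^{in\theta}$ on $\Sigma\times\S^1$, put
$$\|V\|_{\cX_\sigma}=\sum(1+|n|)^4e^{\sigma|n|^\alpha}\|V_n\|_{H^4},\qquad\|V\|_{\cY_\sigma}=\sum(1+|n|)^2e^{\sigma|n|^\alpha}\|V_n\|_{H^2}.$$
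The space $\cY_\sigma$ is a Banach algebra, uniformly for $\sigma\in[1,2]$. Let $J_k$ and $j_k$ act on the $n$-th mode as $J(nk)$ and $j_{nk}$. They are polynomials in $k$ whose coefficients are bounded operators from $\cX_\sigma$ to $\cY_\sigma$. We have to solve
$$\cH_k(U):=J_kU+\cN(j_kU)=0.$$

By (A1) and (A2), the kernel of $J_{k_*}$ is spanned by five real functions: the components $\psi_1,\psi_2,\psi_3$ of $\nu$, together with
$$\psi_4=\phi e^{i\theta}+\bar\phi e^{-i\theta},\qquad\psi_5=\partial_\theta\psi_4.$$
Decompose $V=W+\sum v_i\psi_i$, with $W$ orthogonal in $L^2$ to all the $\psi_i$. Set
$$U=\eps(\psi_4+W),\qquad k=k^0(t)+v_4e_*,\qquad F(V,t)=\eps^{-1}\cH_k(U)-\sum_{i\neq4}v_i\psi_i.$$
Thus $v_4$ corrects the wave vector, and the other $v_i$ are Lagrange multipliers. The map $F$ is holomorphic and bounded, with values in $\cY_\sigma$, for $\|V\|_{\cX_\sigma}<1$ and $t$ in a small complex disk. This holds uniformly in $\sigma\in[1,2]$ and in small $\eps$, including $\eps=0$.

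\medskip

Let $F'$ be the derivative of $F$ in $V$, viewed as a matrix indexed by the Fourier modes. It differs from the matrix $L(0)$ of (\ref{eq-L}), built with $k$ and $q=\cN'(j_kU)$, by an operator of finite rank which affects only the columns $|n'|\leq1$. We have $\|q\|_{\cY_\sigma}\leq C\eps$, so (\ref{eq-q}) holds for real $k$ and small $\eps$.

In this section, matrices are measured in the fixed norms of $H^4$ and $H^2$, unless otherwise stated. On $[-N,N]$ we then have the following.
\begin{itemize}
\item $F'$ is holomorphic in $(V,t)$, with $|F'|_\sigma\leq CN^2$, and it has index $0$ when $k$ is real.
\item The off-diagonal part of the columns $|n'|\geq2$ has norm at most $C\eps N^2$.
\item Any matrix $G$ has norm at most $CN^5|G|_\sigma$ from $\cY_\sigma$ to $\cX_\sigma$.
\end{itemize}

For $\eps=0$, the equation $F=0$ has an analytic solution $V^0(t)$, with $V^0(0)=0$. It is given by $v_i=0$ and $\psi_4+W=\phi_te^{i\theta}+\bar\phi_te^{-i\theta}$, where $\phi_t$ spans $\ker J(k^0(t))$ and $\phi_t-\phi\perp\phi$. We extend it holomorphically in $t$.

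At this solution $F'$ is block diagonal. There is one block for the modes $|n|\leq1$, and the other blocks are the operators $J(nk^0(t))$. The first block is invertible at $t=0$. Indeed, $J_{k_*}W$ and the multipliers span the orthogonal complement of $\psi_4$, and $\partial F/\partial v_4$ has a non-zero component along $\psi_4$ by (A1).

\medskip

We fix $t_0>0$ so small that, for $|t|<2t_0$, the function $V^0(t)$ is small in $\cX_2$ and the first block is invertible. For real $t$ in this range we also require that $\partial_tk^0(t)$ be interior to $\cE$. Finally, using (A3), we require that for each $\gamma\in\Gamma$ there be $p\leq d$ such that $|\partial_t^pk^0\cdot\gamma|\geq|\gamma|/C$ on $(-2t_0,2t_0)$.

Let $k(t)$ be a curve which is $C^3$ close to $k^0$ on a subinterval. The function $k(t)\cdot\gamma$ comes near at most $C|\gamma|$ points of $2\pi\Z$. So the sublevel estimate gives, on this subinterval and for $\kappa$ small,
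\begin{equation}\label{eq-dioph}
\mbox{meas}\{t:\ \dist(k(t)\cdot\gamma,2\pi\Z)\leq3\kappa|\gamma|^{-18}\}\leq C\kappa^{1/3}|\gamma|^{-5}.
\end{equation}
We fix $\kappa$ so that the sum of the right-hand side over $\gamma\neq0$ is at most $t_0/2$. This determines $\ell_0$ and $\delta$.

\subsection{The iteration}

The remaining constants are chosen in this order: a large integer $N_1$, a large $\beta\geq1$, and a small $\eps$. The constants $C$ do not depend on them. For $j\geq1$, put
$$N_{j+1}=N_j^2,\qquad\ell_j=\lfloor(\log N_j)^{1000}\rfloor,\qquad B_j=e^{\beta\ell_j},\qquad\rho_j=1/B_j,$$
$$\sigma_j=1+2^{-j},\qquad\eta_j=\sqrt\eps\,\exp(-N_j^{1/3}).$$
Also put $\sigma_0=2$, $\rho_0=t_0$ and $\cT_0=[-t_0,t_0]$. For every fixed $p$,
\begin{equation}\label{eq-small}
\sup_{j\geq1}\ \eta_j\exp((\log B_j)^p)\longrightarrow0\qquad\mbox{as }\eps\to0.
\end{equation}
Let $P_j$ be the projection on the modes $|n|\leq N_j$. We write $k^j(t)$, $q^j(t)$ and $L^j(t)$ for the objects $k$, $q$ and $L(0)$ attached to $(V^j(t),t)$.

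\begin{proposition}\label{prop-newton}
There are compact sets $\cT_0\supset\cT_1\supset\cdots$, each of measure at least $t_0/2$, and holomorphic maps $V^j=P_jV^j$ on the complex $\rho_j$-neighborhood of $\cT_j$, real for real $t$, such that for $j\geq1$
\begin{enumerate}
\item[(a)] $P_jF(V^j(t),t)=0$ and $\|V^j(t)-V^{j-1}(t)\|_{\cX_{\sigma_j}}\leq\eta_j$;
\item[(b)] $|(P_jF'(V^j(t),t)P_j)^{-1}|_{\sigma_j}\leq B_j$ for $t\in\cT_j$;
\item[(c)] $k^j(t)$ satisfies $(D_{N_j})$ for $t\in\cT_j$.
\end{enumerate}
\end{proposition}

Proof : suppose that everything is constructed up to $j\geq0$, and write $N=N_{j+1}$ and $\ell=\ell_{j+1}$. We first define $\cT_{j+1}$ in such a way that
\begin{equation}\label{eq-inv}
|(P_{j+1}F'(V^j(t),t)P_{j+1})^{-1}|_{\sigma_j}\leq B_{j+1}^{1/2}\qquad\mbox{for }t\in\cT_{j+1}.
\end{equation}

{\em The case $j=0$.} By (A2), only finitely many $t\in\cT_0$ satisfy $nk^0(t)\in\cZ$ for some $2\leq|n|\leq N_1$. We remove small neighborhoods of these points, as well as the sets (\ref{eq-dioph}) for $k^0$, and we keep a compact set $\cT_1$ of measure at least $t_0$. On $\cT_1$, the matrix in (\ref{eq-inv}) is invertible for $\eps=0$. So (\ref{eq-inv}) holds if $\beta$ is large and $\eps$ is small.

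\medskip

{\em The case $j\geq1$.} Let $\cT_{j+1}$ be the set of $t\in\cT_j$ such that
\begin{equation}\label{eq-cond1}
\dist(k^j(t)\cdot\gamma,2\pi\Z)\geq2\kappa|\gamma|^{-18}\qquad\mbox{for }N_j<|\gamma|\leq N,
\end{equation}
and such that, for every interval $I$ of $\ell$ integers contained in $\{N_j/4\leq|n|\leq N\}$,
\begin{equation}\label{eq-cond2}
|L^j_I(t)^{-1}|_{\sigma_j}\leq e^{2\ell^b}.
\end{equation}
We apply Lemma \ref{lem-patch} on $[-N,N]$, with $S=\emptyset$.

For $|n|\leq N_j/2$, take $I_n=[-N_j,N_j]$. By (b), the required inequality is
$$C\eps N^2B_j\leq\tfrac12\exp((1-\alpha)(N_j/2)^\alpha).$$
It holds for all $j$ when $\eps$ is small.

For the other $n$, take an interval as in (\ref{eq-cond2}) with $d_n\geq\ell/3$. The required inequality is
$$CN^2e^{2\ell^b}\leq\tfrac12\exp((1-\alpha)(\ell/3)^\alpha).$$
It holds when $N_1$ is large.

The lemma bounds the inverse by $5\max(B_j,e^{2\ell^b})^3\leq B_{j+1}^{1/2}$, which is (\ref{eq-inv}).

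\medskip

{\em The correction.} Let $t$ move by at most $\rho_{j+1}$ from a point of $\cT_{j+1}$. By Cauchy's estimate, the matrix in (\ref{eq-inv}) changes by at most $CN^2\rho_{j+1}/\rho_j$, which is much smaller than $B_{j+1}^{-1/2}$. So on this complex neighborhood its inverse has norm at most $CN^5B_{j+1}^{1/2}\leq B_{j+1}$ from $\cY_{\sigma_{j+1}}$ to $\cX_{\sigma_{j+1}}$.

For $j\geq1$, the error $F(V^j,t)$ involves only the modes $|n|>N_j$. It therefore comes entirely from $\cN$, and has norm at most $C\eps$ in $\cY_{\sigma_j}$. Hence
$$\|F(V^j,t)\|_{\cY_{\sigma_{j+1}}}\leq r_j:=C\eps\exp(-2^{-j-1}N_j^\alpha).$$
For $j=0$, we take $r_0=C\eps$. When $\eps$ is small, $CB_{j+1}^2r_j\leq1$ and $2B_{j+1}r_j\leq\eta_{j+1}$ for all $j$.

The contraction mapping theorem now gives a solution $V^{j+1}$ of $P_{j+1}F=0$ within distance $2B_{j+1}r_j$ of $V^j$. It is holomorphic in $t$ and real for real $t$. This proves (a).

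The matrix in (b) differs from the one in (\ref{eq-inv}) by at most $CN^2\eta_{j+1}$, so (b) follows from (\ref{eq-small}).

For $|\gamma|\leq N$, all the corrections from step $j$ onwards change $k^j\cdot\gamma$ by at most $CN\eta_{j+1}\leq\kappa N^{-18}$. So (c) follows from (\ref{eq-cond1}) and from the choice of $\cT_1$.

The measure of the sets $\cT_j$ is estimated in the next subsection. \cqfd

\subsection{The excluded parameters}

Let $j\geq1$, $N=N_{j+1}$ and $\ell=\ell_{j+1}$. The domain of $V^j$ is too thin for our purpose, so we replace $V^j$ by an earlier approximation.

Let $i\geq0$ be the largest index such that $\rho_i\geq N^{-1/10}$. It exists when $N_1$ is large, and $i<j$. We have $\log N\leq10\log B_{i+1}$, so (a) and (\ref{eq-small}) give
\begin{equation}\label{eq-early}
\|V^j-V^i\|_{\cX_{\sigma_j}}\leq2\eta_{i+1}\leq e^{-\ell}\qquad\mbox{on }\cT_j.
\end{equation}
By (a), (\ref{eq-small}) and Cauchy's estimates, $V^i-V^0$ and its first three derivatives in $t$ are as small as we wish on the $\rho_i/2$-neighborhood of $\cT_i$.

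\medskip

{\em Condition (\ref{eq-cond1}).} Cover $\cT_j$ by $CN^{1/10}$ intervals contained in this neighborhood. For the vectors $\gamma$ in (\ref{eq-cond1}), this is at most $C|\gamma|$ intervals. By (\ref{eq-early}), a parameter at which (\ref{eq-cond1}) fails belongs to the set (\ref{eq-dioph}) for the curve $k^i$. So these parameters have measure at most
$$\sum_{|\gamma|>N_j}C|\gamma|^{-4}\leq C/N_j.$$

{\em Condition (\ref{eq-cond2}).} Fix $I$ and $n\in I$, so that $|n|\geq\sqrt N/4$. Cover $\cT_j$ by $C|n|$ intervals $\{t_*+s/n:-1\leq s\leq1\}$, with $t_*\in\cT_j$. On each of them we apply Proposition \ref{prop-ldt} to the interval $I-n$, with
$$k=k^j(t_*),\quad q=q^j(t_*),\quad\sigma=\sigma_j,\quad\xi=nk,\quad e=\partial_tk^i(t_*),$$
$$A(s)=L^i_I(t_*+s/n).$$

Let us check the hypotheses. Condition $(D_\ell)$ follows from (c), since $\ell\leq N_j$. We have $e\in\cE$. The family $A(s)$ is holomorphic for $|s|<2$, since $2/|n|<\rho_i/2$. For $n'\in I$, Taylor's formula and (\ref{eq-early}) give
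$$|n'k^i(t_*+s/n)-(n'k+se)|\leq C\ell/|n|,\qquad\|q^i(t_*+s/n)-q\|_{\cY_{\sigma_j}}\leq C/|n|.$$
So in the norms at $\xi$,
$$|A(s)-L_{I-n}(\xi+se)|_{\sigma_j}\leq C\ell N^{-1/2}\leq\delta\exp(-\ell^{\,0.0001}).$$
The last inequality holds for $N_1$ large, because $\ell^{\,0.0001}\leq(\log N)^{0.1}$.

The proposition applies, and we return to the fixed norms. Outside a set of parameters $t$ of measure $e^{-\ell^c}/|n|$, we get $|L_I^i(t)^{-1}|_{\sigma_j}\leq CN^6e^{\ell^b}$. For $t\in\cT_j$, (\ref{eq-early}) gives $|L^j_I(t)-L^i_I(t)|_{\sigma_j}\leq CN^2e^{-\ell}$, and (\ref{eq-cond2}) follows. Summing over the covering and over $I$, we exclude a measure at most $CNe^{-\ell^c}$.

\medskip

Since $\ell^c\geq\frac12(\log N)^5$, the total measure of $\cT_j\setminus\cT_{j+1}$ is at most $C/N_j$. The sum over $j\geq1$ is less than $t_0/2$ when $N_1$ is large. This completes the proof of Proposition \ref{prop-newton}.

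\subsection{Proof of Theorem \ref{th3}}

Let $t\in\bigcap\cT_j$, a set of measure at least $t_0/2$. The sequence $V^j(t)$ converges in $\cX_1$ to a real solution $V$ of $F(V,t)=0$. The corresponding $k$ and $U$ satisfy items 1 and 2 of the theorem; note that $U_1=\eps(\phi+W_1)$ with $W_1\perp\phi$. Moreover
\begin{equation}\label{eq-mult}
\cH_k(U)=\eps\sum_{i\neq4}v_i\psi_i.
\end{equation}
It remains to see that the multipliers vanish.

Let $\omega_U$ and $\nu_U$ be the area density and the unit normal of the graphs of the functions $u_\theta$, seen as functions on $\Sigma\times\S^1$. By the first variation formula, the components of $\cH_k(U)\,\omega_U\nu_U$ are divergences along the leaves $\{(x,\theta+k\cdot x):x\in M\}$. So is
$$\partial_\theta\omega_U+\cH_k(U)\,\omega_U(\nu\cdot\nu_U)\,\partial_\theta U.$$
Such a divergence has the form $\mbox{div}\,Z+k^T\!\cdot\partial_\theta Z$, so its integral over $\Sigma\times\S^1$ is zero.

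Hence $\cH_k(U)$ is orthogonal to the three components of $\omega_U\nu_U$ and to the function $\eps^{-1}\omega_U(\nu\cdot\nu_U)\partial_\theta U$. These four functions are uniformly close to $\psi_1,\psi_2,\psi_3,\psi_5$, because $t_0$ and $\eps$ are small. So (\ref{eq-mult}) forces $v_1=v_2=v_3=v_5=0$.

Finally, $U$ is a smooth function of $\theta$ with values in $H^4(\Sigma)\subset C^{2,1/2}(\Sigma)$. Schauder estimates, applied to $\cH(u_\theta)=0$ and to its derivatives in $\theta$, show that $U$ is smooth. \cqfd

\section{Quasi-periodicity}

We now prove Theorems \ref{th1} and \ref{th2}. Let $M$ be P or D. By Proposition \ref{prop-arc}, Theorem \ref{th3} applies with $d=3$ and with $d=2$. Let $M_\theta$ be the normal graph of $u_\theta$. For small $\eps$, it is a properly embedded minimal surface of bounded curvature, diffeomorphic to $M$.

\subsection{The hypersurface}

In the 4-torus $\R^3/\Lambda\times\S^1$, use the coordinates
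$$(x,r,\theta)\mapsto(x+r\nu,\ \theta+r\,k\cdot\nu)$$
on a tubular neighborhood of $\Sigma\times\S^1$. Let $\cM$ be the smooth closed hypersurface $r=U(x,\theta)$, and let $\iota_\theta(y)=(y,\theta+k\cdot y)$ for $y\in\R^3$.

The image of $\iota_\theta$ is dense, since $k\cdot\Lambda$ is dense modulo $2\pi$. The $r$-lines are tangent to the images of the maps $\iota_\theta$, so these maps are transverse to $\cM$. By construction $\iota_\theta^{-1}(\cM)=M_\theta$. Hence $M_\theta$ is a section of rank $4$.

The recurrence can also be seen directly. For $\gamma\in\Lambda$ we have
$$M_\theta-\gamma=M_{\theta+k\cdot\gamma},$$
and every large enough ball contains a lattice vector $\gamma$ with $k\cdot\gamma$ close to $2\pi\Z$.

\subsection{The symmetries}

\begin{proposition}\label{prop-sym}
For small $\eps$, the linear parts of the isometries of $\R^3$ preserving $M_\theta$ form a finite group. The group of translations preserving $M_\theta$ is trivial if $d=3$ and infinite cyclic if $d=2$.
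\end{proposition}

Proof : the function $f=\dist(\cdot,M)$ is $\Lambda$-periodic. Since $M$ is not flat, $f$ is not constant along any direction. So it has non-zero Fourier coefficients at three independent vectors $\zeta_1,\zeta_2,\zeta_3\in\Lambda^*$.

Let $g$ be an isometry preserving $M_\theta$, with linear part $O$. Then $|f\circ g-f|\leq C\eps$ on $\R^3$. For small $\eps$, the mean value of $(f\circ g)(y)\,e^{-i\zeta_p\cdot y}$ over $\R^3$ is therefore not zero. Hence $O\zeta_p\in\Lambda^*$ for $p=1,2,3$, which leaves finitely many possibilities for $O$.

Suppose now that $g$ is the translation by $v$. Applying the same estimate to all powers of $g$, we get $|e^{in\zeta_p\cdot v}-1|\leq C\eps$ for all $n\in\Z$. So $\zeta_p\cdot v\in2\pi\Z$ for $p=1,2,3$. Consequently $\gamma=n_0v\in\Lambda$, for a positive integer $n_0$ independent of $v$.

Then $u_{\theta+k\cdot\gamma}=u_\theta$. By density of the leaves in $\Sigma\times\S^1$, the function $U$ is invariant under the rotation of angle $k\cdot\gamma$. Since $U_1\neq0$, this gives $k\cdot\gamma\in2\pi\Z$, so $\gamma\in\Pi^\perp$ by item 1 of Theorem \ref{th3}.

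Conversely, every vector of $\Lambda\cap\Pi^\perp$ is a period of $M_\theta$. This group has rank $3-d$, and the proposition follows. \cqfd

For $d=3$, the isometry group of $M_\theta$ is finite, which proves Theorem \ref{th1}. For $d=2$, the quotient of $M_\theta$ by its group of translations is a properly embedded minimal surface in $\R^2\times\S^1$ with finite isometry group, which proves Theorem \ref{th2}.

\end{document}
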